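\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cl}{\overline}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}

\title[Infinite motivic cohomology modulo all primes]{Abelian varieties with infinite motivic cohomology modulo all primes}
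\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Schoen and Scavia, $CH^2(E^3)/\ell$ is infinite when $E$ is the Fermat cubic over $\cl{\Q}$ and $\ell>5$ is prime. We prove that $CH^{g-1}(A,g-3;\Z/\ell)$, or equivalently the unramified cohomology group $H^g_{\nr}(A,\Z/\ell)$, is infinite for every prime $\ell$ and every abelian variety $A$ of dimension $g\in\{3,4,5\}$ over an algebraically closed field of characteristic zero. We also determine exactly which higher Chow groups with coefficients in $\Z/\ell$ of a power of an elliptic curve are infinite. The classes come from complements of theta divisors, and we detect them by estimating the Hodge--Tate decomposition along a Hecke orbit.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic zero, and let $\ell$ be a prime. The motivic cohomology of $X$ modulo $\ell$ consists of the higher Chow groups $CH^i(X,j;\Z/\ell)$ with $j\geq 0$. For $j=0$ these are the groups $CH^i(X)/\ell$. Comparison with \'etale cohomology shows that $CH^i(X,j;\Z/\ell)$ is finite unless
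\begin{equation}\label{range}
j+2\leq i\leq d-1;
\end{equation}
see \cite[Lemma 2.4]{AZ}. On the edge $i=j+2$ of this range, one recovers unramified cohomology up to finite groups. Indeed, the Beilinson--Lichtenbaum theorem \cite{GL,Vo} and Bloch--Ogus theory \cite{BO} give exact sequences
\begin{equation}\label{bl}
H^q(X,\Z/\ell^r)\to H^q_{\nr}(X,\Z/\ell^r)\to CH^{q-1}(X,q-3;\Z/\ell^r)\to H^{q+1}(X,\Z/\ell^r).
\end{equation}

The first case allowed by (\ref{range}) is $(d,i,j)=(3,2,0)$. The following theorem is due to Schoen \cite{Schoen} for $\ell\equiv 1\pmod 3$, and to Scavia \cite{Scavia} for the other primes.

\begin{thm}[Schoen, Scavia]\label{old}
If $E$ is the Fermat cubic curve over an algebraically closed field of characteristic zero and $\ell>5$ is prime, then $CH^2(E^3)/\ell$ is infinite.
\end{thm}

More is known for very general complex varieties. Following Rosenschon--Srinivas \cite{RS}, Totaro \cite{Totaro} proved that $CH^2/\ell$ of a very general principally polarized abelian threefold is infinite for every $\ell$. Diaz \cite{Diaz} treated products of very general elliptic curves. By taking products with further very general elliptic curves, Alexandrou--Zhou \cite[Corollary 1.5]{AZ} obtained complex examples for every triple $(d,i,j)$ satisfying (\ref{range}). These arguments need transcendental parameters, and so they do not apply to varieties over $\cl{\Q}$.

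We extend Theorem \ref{old} to the whole range (\ref{range}), and also to abelian fourfolds and fivefolds, which may be simple. There is no hypothesis on the prime, the field of definition or the reduction type.

\begin{thm}\label{main}
Let $A$ be an abelian variety of dimension $d$ over an algebraically closed field of characteristic zero. Suppose that $A$ has an abelian subvariety of dimension $g\in\{3,4,5\}$, possibly equal to $A$. Then $CH^i(A,j;\Z/\ell)$ is infinite for all primes $\ell$, all $j\geq g-3$, and all $i$ such that $j+2\leq i\leq d-1$.
\end{thm}

For $g=3$, the conditions on $i$ and $j$ are exactly (\ref{range}). This gives the following optimal statement, which applies in particular to the Fermat cubic over $\cl{\Q}$.

\begin{cor}\label{cor-powers}
Let $E$ be an elliptic curve over an algebraically closed field of characteristic zero, let $\ell$ be a prime and let $j\geq0$. Then $CH^i(E^d,j;\Z/\ell)$ is infinite if and only if $j+2\leq i\leq d-1$.
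\end{cor}

For unramified cohomology, the complementary factor need not be abelian.

\begin{thm}\label{unram}
Let $A$ be an abelian variety of dimension $g\in\{3,4,5\}$ and $Y$ be a smooth projective variety, both over an algebraically closed field of characteristic zero. If $H^0(Y,\Omega^m)\neq 0$, then $H^{g+m}_{\nr}(A\times Y,\Z/\ell)$ is infinite for all primes $\ell$. In particular, $H^g_{\nr}(A,\Z/\ell)$ is infinite.
\end{thm}

\begin{cor}\label{cor-top}
Let $A$ be an abelian variety of dimension $d$ over an algebraically closed field of characteristic zero, all of whose simple factors have dimension at most $5$, and let $\ell$ be a prime. Then $H^d_{\nr}(A,\Z/\ell)$ is infinite if and only if $d\geq 3$. If $d\geq3$, the unramified Witt group of $A$ is also infinite.
\end{cor}

We expect Corollary \ref{cor-top} to hold without the bound on the simple factors, but we do not prove this. Theorem \ref{criterion} below is valid in every dimension. Its main hypothesis is a case of the general Hodge conjecture, which is known for $g\leq 5$; see Remark \ref{higher}.

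\medskip

The classes that we use are those of $H^g(B-\Theta)$, where $B$ is a principally polarized abelian variety isogenous to $A$ whose theta divisor $\Theta$ is smooth. For $g=3$ they account for the Ceresa cycle. For $g=4$ and $g=5$ they are unramified by theorems of Izadi--van Straten \cite{IvS} and Izadi--Tam\'as--Wang \cite{ITW}. The idea of varying $B$ in an isogeny class is due to Nori \cite{Nori}. The idea of using Hodge theory at the prime $\ell$ to show that classes survive at the generic point is due to Bloch--Esnault \cite{BE}; see also Farb--Kisin--Wolfson \cite{FKW}.

To show that these classes span an infinite group, we compare two growth rates. We choose a sequence $B_n$ of increasingly ramified points in the Hecke orbit of $A$. If $H^g_{\nr}(A,\Z/\ell)$ were finite, a certain Hodge--Tate period on the integral cohomology of $B_n-\Theta_n$ would have norm $O(\ell^n)$. The relative comparison theorem shows that this norm is at least a constant times $\ell^{3n}$. The geometric reason is that the periods of the volume form on $B$ are affine-linear along lines of rank one in the Siegel space, whereas its periods relative to $\Theta$ are not.

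\subsection*{Notation}
From now on we write $p$ for the prime $\ell$. We set $F\coloneqq\cl{\Q}_p$, and we let $C$ be its completion, with $|p|=1/p$. We fix a compatible system of $p$-power roots of unity and usually omit Tate twists. Varieties are defined over $F$ unless we say otherwise. We abbreviate ``principally polarized abelian variety'' to ppav.

We write $\on{Aut}(F)$ for the group of all field automorphisms of $F$, continuous or not. For $\sigma\in\on{Aut}(F)$, base change along $\sigma$ identifies the \'etale cohomology of a variety $X$ with that of its conjugate $X^\sigma$.

For a smooth variety $U$, we set $H^q(U,C)\coloneqq H^q(U,\Q_p)\otimes_{\Q_p}C$, and similarly with compact supports. The variety $U$ has a model over a finite extension $K/\Q_p$, and these representations of $G_K=\on{Gal}(F/K)$ are Hodge--Tate \cite{Beilinson}. Thus $H^q(U,C)$ is graded by Hodge--Tate weights, where $\Q_p(-1)$ has weight $1$. We let $\Pi_i$ be the projector onto the part of weight $i$. By Sen's theorem \cite[Theorem 1]{Sen}, the operator $\sum_i i\Pi_i$ lies in the $C$-span of the Lie algebra of the image of $G_K$. In particular, each $\Pi_i$ is a $C$-linear combination of elements of $G_K$, acting $C$-linearly.

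Let $S$ be a quasi-projective $F$-scheme. The Berkovich space $S_C^{\an}$ is locally compact, and it is metrizable because $C$ has a countable dense subfield. A subset of $S(C)$ is \emph{bounded} if it is contained in a compact subset of $S_C^{\an}$. Images of bounded sets are bounded, and so are their preimages under finite morphisms. Given a bounded set and a vector bundle on $S$, a finite number of affinoid trivializations defines norms $|\cdot|$ on the fibers at the points of the set. These norms are well defined up to a bounded factor. Finally, $a\ll b$ means that $a\leq cb$ for a constant $c$ independent of the point or index being varied, and $a\asymp b$ means that $a\ll b\ll a$.

\section{The Hodge--Tate map and coniveau}\label{sec-ht}

Let $U$ be a smooth variety, and let $\nu$ be the projection from the pro-\'etale site to the \'etale site of the rigid space attached to $U_C$. By \cite[Proposition 3.23]{ScholzeSurvey}, there are canonical isomorphisms $R^q\nu_*\widehat{\mc O}\cong\Omega^q(-q)$. The map $\widehat{\Z}_p\to\widehat{\mc O}$ therefore induces the \emph{Hodge--Tate map}
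\[\HT\colon H^q(U,\Q_p)\to H^0(U_C^{\an},\Omega^q)(-q).\]
It is compatible with pullbacks, products and Galois actions. If $U$ is proper, the Hodge--Tate spectral sequence \cite[Theorem 3.20]{ScholzeSurvey} shows that $\HT$ maps the part of weight $q$ of $H^q(U,C)$ isomorphically onto $H^0(U,\Omega^q)\otimes C$.

The next lemma is a variant of the theorems of \cite{BE} and \cite{FKW}. It assumes vanishing modulo all powers of $p$, and in exchange it needs no hypothesis on the reduction.

\begin{lemma}\label{vanish}
Let $\alpha\in H^q(U,\Z_p)$. If the image of $\alpha$ in $H^q(F(U),\Z/p^r)$ is zero for all $r\geq1$, then $\HT(\alpha)=0$.
\end{lemma}

\begin{proof}
Let $d=\dim U$, and let $\T$ be the affinoid torus with ring $C\ang{T_1^{\pm1},\dots,T_d^{\pm1}}$. For a $q$-form $\eta$ on $\T$, let $|\eta|$ be the largest Gauss norm of its coefficients with respect to the $dT_i$. By \cite[Lemmas 4.10 and 5.5]{Scholze}, $H^q(\T,\widehat{\mc O}^+)$ is a finitely generated $\mc O^+(\T)$-module up to bounded $p$-power torsion. Hence there is a constant $c$ such that $|\HT(\beta)|\leq c$ for all $\beta\in H^q(\T,\widehat{\Z}_p)$.

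Every point of $U(C)$ lies in an open subspace isomorphic to $\T$. Fix one, and let $\eta$ be the restriction of $\HT(\alpha)$ to it. Given $r$, there is a dense open $U_r\subset U$ on which $\alpha$ becomes divisible by $p^r$. Let $h$ be a non-zero function on $\T$ which vanishes outside $U_r$. Choose $a\in(\mc O_C^\times)^d$ such that, on the residue class of $a$, the absolute values of $h$ and of the coefficients of $\eta$ are equal to their Gauss norms. The map $\iota\colon\T\to\T$ given by $T\mapsto a+pT$ lands in $U_r$, and so
\[p^{-q}|\eta|=|\iota^*\eta|=|\HT(\iota^*\alpha)|\leq cp^{-r}.\]
Since $r$ is arbitrary, $\eta=0$.
\end{proof}

Let $X$ be a smooth projective variety. We define
\[\U^q(X)\subset\varinjlim_{\emptyset\neq U\subset X}H^q(U,\Q_p)\]
as the subspace of classes which are defined on the complement of a closed subset of codimension at least $2$. It is a filtered union of finite-dimensional Hodge--Tate representations, and there is a natural map
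\[\rho\colon\U^q(X)\to\widehat H^q_{\nr}(X)\coloneqq\Big(\varprojlim_r H^q_{\nr}(X,\Z/p^r)\Big)\otimes\Q.\]
By the rigid-analytic Riemann extension theorem \cite{Lu} and GAGA, $\HT$ maps $\U^q(X)$ to $H^0(X,\Omega^q)\otimes C(-q)$. By Galois equivariance, its $C$-linear extension kills all weights other than $q$. By Lemma \ref{vanish}, it kills $\on{Ker}(\rho)$.

\begin{defin}
Let $A$ be an abelian variety of dimension $g$. For $\sigma\in\on{Aut}(F)$, we let $h_\sigma$ be the linear form
\[h_\sigma\colon\U^g(A)\otimes C\cong\U^g(A^\sigma)\otimes C\xrightarrow{\HT}H^0(A^\sigma,\Omega^g)\otimes C\cong C,\]
which is well defined up to a non-zero scalar. We let $\Sigma(A)$ be the $C$-span of all the $h_\sigma$.
\end{defin}

The dimension of $\Sigma(A)$ does not change if we conjugate $A$. It is also invariant under isogenies, because an isogeny $A\to A'$ induces a surjection $\Sigma(A)\to\Sigma(A')$.

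\begin{prop}\label{product}
Suppose that $\Sigma(A)$ is infinite-dimensional, and let $Y$ be a smooth projective variety with $H^0(Y,\Omega^m)\neq0$. Then the map
\[\U^g(A)\otimes H^m(Y,\Q_p)\to\widehat H^{g+m}_{\nr}(A\times Y),\qquad\alpha\otimes\beta\mapsto\rho(\alpha\times\beta),\]
has infinite-dimensional image.
\end{prop}

\begin{proof}
For each $\sigma$, compose the Hodge--Tate map of $Y^\sigma$ with a non-zero linear form on $H^0(Y^\sigma,\Omega^m)$. This gives a non-zero linear form $h'_\sigma$ on $H^m(Y,C)$. By Lemma \ref{vanish}, applied on $(A\times Y)^\sigma$, the form $h_\sigma\otimes h'_\sigma$ vanishes on the kernel of our map. If the image were finite-dimensional, these forms would span a finite-dimensional space $W$. Each $h_\sigma$ is equal to $w(-\otimes\beta)$ for some $w\in W$ and some $\beta$ in a fixed basis of $H^m(Y,\Q_p)$. Hence $\Sigma(A)$ would be finite-dimensional.
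\end{proof}

\section{The theta divisor}\label{sec-theta}

Let $B$ be a ppav of dimension $g\geq3$ with smooth theta divisor $\Theta$. The kernel of the Gysin map $H^{g-1}(\Theta,\Q_p)\to H^{g+1}(B,\Q_p)$ is called the \emph{primal cohomology} of $\Theta$. It is dual to $Q\coloneqq H^{g-1}(\Theta)/H^{g-1}(B)$. The sequence $0\to\mc O_B\to\mc O_B(\Theta)\to\Omega^{g-1}_\Theta\to0$ gives $h^{g-1,0}(\Theta)=g=h^{g-1,0}(B)$. Therefore the Hodge filtration of $Q$ satisfies
\begin{equation}\label{levels}
\on{gr}^iQ=0\quad\text{unless}\quad 1\leq i\leq g-2.
\end{equation}

\subsection{The theorems of Izadi--van Straten and Izadi--Tam\'as--Wang}
In view of (\ref{levels}), the general Hodge conjecture predicts that the next statement holds for all $g$.

\begin{thm}[Izadi--van Straten, Izadi--Tam\'as--Wang]\label{ghc}
If $g\in\{3,4,5\}$, the primal cohomology of $\Theta$ restricts to zero on a dense open subset of $\Theta$.
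\end{thm}

For $g=3$ this is the Lefschetz $(1,1)$ theorem. For a general complex ppav, it is proved in \cite{IvS} when $g=4$, and it is the main theorem of \cite{ITW} when $g=5$. The statement for every smooth theta divisor follows, because the moduli space of ppav is irreducible and coniveau is preserved by specialization in smooth proper families.

The residue of a class in $H^g(B-\Theta,\Q_p)$ is primal. If the primal cohomology vanishes on $\Theta-Z$, the Gysin sequence shows that the class extends to $B-Z$. Thus the conclusion of Theorem \ref{ghc} gives a map
\begin{equation}\label{to-u}
H^g(B-\Theta,\Q_p)\to\U^g(B).
\end{equation}

\subsection{Good pairs}\label{good-pairs}
The Poincar\'e dual of $H^g(B-\Theta)$ is $H^g_c(B-\Theta)=H^g(B,\Theta)$. By the weak Lefschetz theorem, it fits in an exact sequence
\begin{equation}\label{ext}
0\to Q\to H^g(B,\Theta)\to H^g(B)_{\on{prim}}\to0.
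\end{equation}

Let $\mc S$ be the moduli space of ppav of dimension $g$ with a level $3$ structure and a smooth symmetric theta divisor. It is smooth and quasi-projective, and it is finite over a dense open subset of the coarse moduli space of ppav. We let
\[\mc D=\mc D^0\oplus\mc D^1,\qquad \mc E=\mc E^0\oplus\dots\oplus\mc E^g\]
be the graded bundles on $\mc S$ associated with the Hodge filtrations of $H^1_{\dR}(B)$ and $H^g_{\dR}(B,\Theta)$. For each tangent vector $\xi$ of $\mc S$, the Gauss--Manin connection induces an operator $\theta(\xi)$ of degree $-1$ on $\mc D$ and on $\mc E$. The natural map $\mc E\to\bigwedge^g\mc D$ commutes with $\theta(\xi)$. By (\ref{levels}) and (\ref{ext}),
\begin{equation}\label{inj}
\mc E^i\to\textstyle\bigwedge^g\mc D\ \text{ is injective on fibers for }i\in\{0,g-1,g\}.
\end{equation}

The Kodaira--Spencer isomorphism identifies the tangent space of $\mc S$ with the space of symmetric maps $\mc D^1\to\mc D^0$, that is, with $\on{Sym}^2\mc D^0$. For each line $L$ in $\mc D^0=H^1(B,\mc O)$, there is therefore a tangent vector $\xi_L$, unique up to a scalar, such that $\theta(\xi_L)\mc D^1=L$.

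\begin{defin}
Let $B$ be a ppav and $L\subset H^1(B,\mc O)$ be a line. The pair $(B,L)$ is \emph{good} if $\Theta$ is smooth and $\theta(\xi_L)^2\colon\mc E^g\to\mc E^{g-2}$ is non-zero at $B$.
\end{defin}

Let $\mc P$ be the coarse moduli space of all pairs $(B,L)$. It is irreducible, and the good pairs form an open subset $\mc P^\circ\subset\mc P$ which is defined over $\Q$. For $g=3$, the next proposition amounts to the non-vanishing of the infinitesimal invariant of the Ceresa cycle, which was computed by Collino--Pirola \cite{CP}.

\begin{prop}\label{good-exists}
For all $g\geq3$, the open subset $\mc P^\circ$ is not empty.
\end{prop}

\begin{proof}
We may work over $\C$, with the family $B_\tau=\C^g/(\Z^g+\tau\Z^g)$ over the Siegel space. Let $\Theta_\tau$ be the zero locus of the theta function $\vartheta(z,\tau)$. Where $\Theta_\tau$ is smooth, the form $\omega=dz_1\wedge\dots\wedge dz_g$ generates $\on{Fil}^gH^g(B_\tau,\Theta_\tau)$. For a non-zero $w\in\C^g$, let $\partial_w$ be the constant vector field in the direction of the matrix $ww^t$. Its Kodaira--Spencer map has rank one, so at each point it is of the form $\xi_L$.

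The periods of $\omega$ on $H_g(B_\tau,\Z)$ are linear combinations of minors of $\tau$, hence are killed by $\partial_w^2$. Therefore $\nabla_{\partial_w}^2\omega$ lies in $Q$. By (\ref{levels}), we have $Q\cap\on{Fil}^{g-1}=0$. It is thus enough to find a relative period of $\omega$ which is not killed by $\partial_w^2$.

There exists $\tau_0$ such that $\Theta_{\tau_0}$ has an ordinary double point $z_0$; see \cite{Debarre} or \cite{GSM}. By the Morse lemma with parameters, there are fiber coordinates $x_1,\dots,x_g$ near $(z_0,\tau_0)$ such that
\[\vartheta=x_1^2+\dots+x_g^2-\varphi(\tau),\qquad\varphi(\tau_0)=0.\]
By the heat equation, $-4\pi i\,\partial_w\varphi(\tau_0)$ is the value at $w$ of the Hessian of $\vartheta(\cdot,\tau_0)$ at $z_0$. We choose $w$ so that this value is not zero. For $\tau$ near $\tau_0$ with $\Theta_\tau$ smooth, the balls
\[\Delta_\tau=\{x=\sqrt{\varphi(\tau)}\,u:\ u\in\R^g,\ |u|\leq1\}\]
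form, locally in $\tau$, a flat section of $H_g(B_\tau,\Theta_\tau)$. Expanding $\omega$ in a power series, we get $\int_{\Delta_\tau}\omega=\varphi^{g/2}c$, where $c$ is holomorphic and $c(\tau_0)\neq0$. Hence
\[\partial_w^2\int_{\Delta_\tau}\omega=\varphi^{g/2-2}\Big(\frac{g(g-2)}4(\partial_w\varphi)^2c+O(\varphi)\Big).\]
Since $g\geq3$, this is non-zero for $\tau$ close enough to $\tau_0$.
\end{proof}

\section{Hodge--Tate decompositions}

\subsection{Conjugate decompositions}\label{conjugate}
Let $A$ be a ppav of dimension $g$. We set $V\coloneqq H^1(A,C)$, and we let $\ang{\ ,\ }$ be the symplectic form on $V$ given by the polarization. We write $V=V_0\oplus V_1$ for the Hodge--Tate decomposition. For each $\sigma\in\on{Aut}(F)$, the Hodge--Tate decomposition of $A^\sigma$ gives another decomposition $V=V_0^\sigma\oplus V_1^\sigma$. All these summands are Lagrangian.

\begin{lemma}\label{position}
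If $g\in\{3,4,5\}$, there exist $\sigma,\sigma'\in\on{Aut}(F)$ such that $V_0^\sigma\cap V_0^{\sigma'}$ has dimension at most $1$.
\end{lemma}

\begin{proof}
Let $k\subset F$ be a finitely generated field over which $A$, its polarization and its endomorphisms are defined. Let $G\subset\on{GL}(V)$ be the Zariski closure of the image of $\on{Aut}(F/k)$. After enlarging $k$, we may assume that $G$ is connected. By Faltings' theorem \cite[Chapter VI]{FW}, $G$ is reductive and its commutant is $\on{End}(A)\otimes C$. Set $\mathfrak g\coloneqq(\on{Lie}G+C\cdot\on{id})\cap\mathfrak{sp}(V)$.

Let $J_\sigma$ be the operator which equals $-1$ on $V_0^\sigma$ and $1$ on $V_1^\sigma$. The field $\sigma(k)$ lies in a finite extension $K$ of $\Q_p$, and $\sigma^{-1}G_K\sigma\subset\on{Aut}(F/k)$. Hence $J_\sigma\in\mathfrak g$ by Sen's theorem. The center of $\mathfrak g$ is contained in $\on{End}(A)\otimes C$, on which the trace form is non-degenerate. Thus the central component of $J_\sigma$ is determined by the numbers
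\[\on{tr}(J_\sigma\psi)=\sigma\big(\on{tr}(\psi\mid H^0(A,\Omega^1))-\on{tr}(\psi\mid H^1(A,\mc O))\big),\qquad\psi\in\on{End}(A).\]
Choose a field isomorphism $F\cong\C$, and let $\kappa\in\on{Aut}(F)$ be complex conjugation. The two traces on the right are exchanged by $\kappa$. Therefore $J_{\on{id}}$ and $J_\kappa$ have opposite central components.

Choose a Cartan subalgebra $\mathfrak t\subset\mathfrak g$ and a symplectic basis of $V$ in which it is diagonal, so that $\mathfrak t\subset C^g$. The $G(C)$-conjugates of $J_{\on{id}}$ in $\mathfrak t$ form a Weyl orbit contained in $\{\pm1\}^g$, and the same holds for $J_\kappa$. The average of each orbit is its central component. Hence the half-sum of the uniform measures on the two orbits has mean zero.

Let $J,J'$ be independent random elements for this measure, and let $\delta$ be the number of coordinates in which they differ. The expectation of $\delta$ is $g/2$, and $\delta=0$ with positive probability. Suppose that we always have $\delta\leq g-2$. Then $g/2<g-2$, so $g=5$ and $\delta\leq3$. Now $\delta$ is even exactly when the coordinates of $J$ and of $J'$ have the same product, and this has probability at least $1/2$. So the expectation of $\delta$ is strictly smaller than $(2+3)/2$, a contradiction.

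Thus $\delta\geq g-1$ for some $J,J'$, and their $(-1)$-eigenspaces meet in dimension $g-\delta\leq1$. This means that $\dim(V_0^\sigma\cap\gamma V_0^{\sigma''})\leq1$ for some $\sigma,\sigma''\in\{\on{id},\kappa\}$ and some $\gamma\in G(C)$. The condition is open in $\gamma$, so we may take $\gamma$ in the image of $\on{Aut}(F/k)$. Then $\gamma V_0^{\sigma''}$ is of the form $V_0^{\sigma'}$.
\end{proof}

\begin{lemma}\label{functional}
Suppose that $\Sigma(A)$ is finite-dimensional and that $\dim(V_0\cap V_0^\sigma)\leq1$ for some $\sigma$. Then there exist $\epsilon\in\{0,1\}$ and $f\in\Sigma(A)$ such that $f=f\circ\Pi_\epsilon$ and $f$ is non-zero on $H^g(A,C)$.
\end{lemma}

\begin{proof}
On $H^g(A,C)=\bigwedge^gV$, the form $h_\sigma$ is the projection onto $\bigwedge^g(V/V_0^\sigma)$. By assumption it is non-zero on $\big(\bigwedge^{g-1}V_0\big)\wedge V$, which is the sum of the parts of weight $0$ and $1$. So $f\coloneqq h_\sigma\circ\Pi_\epsilon$ is non-zero on $H^g(A,C)$ for some $\epsilon\in\{0,1\}$.

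Let $K/\Q_p$ be a finite extension over which $A$ is defined. For $\gamma\in G_K$, the form $h_\sigma\circ\gamma$ is a multiple of $h_{\sigma\gamma}$. By Sen's theorem, on each finite-dimensional subrepresentation $N\subset\U^g(A)$ the form $f$ agrees with some element of $\Sigma(A)$. Since $\Sigma(A)$ is finite-dimensional, this element is unique once $N$ is large enough. It is then independent of $N$, and so it is equal to $f$.
\end{proof}

\subsection{Decompositions in families}
Consider the two lisse $\Z_p$-sheaves on $\mc S$ with stalks
\[H^1(B,\Z_p)\qquad\text{and}\qquad H^g_c(B-\Theta,\Z_p)/\on{tors}.\]
These lattices define norms $\|\cdot\|$ on $H^1(B,C)$ and $H^g_c(B-\Theta,C)$.

By Scholze's comparison theorem \cite[Theorem 8.8]{Scholze}, the higher direct images of $\Z_p$ under a smooth projective morphism $\pi\colon X\to S$ of smooth varieties over a finite extension of $\Q_p$ are de Rham, and they are associated with relative de Rham cohomology. The comparison is induced by filtered quasi-isomorphisms
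\[R\pi_*\widehat{\Z}_p\otimes\OB\longrightarrow R\pi_*(\OB\otimes\Omega^\bullet_{X/S})\longleftarrow R\pi_*\Omega^\bullet_{X/S}\otimes\OB,\]
which are compatible with connections and natural in $\pi$. Applying this to the inclusion of the universal theta divisor in the universal abelian scheme and taking mapping fibers, we get the same statement for $H^g(B,\Theta)$. Thus our two sheaves are de Rham, with associated graded bundles $(\mc D,\theta)$ and $(\mc E,\theta)$. At a point $s=(B,\Theta)\in\mc S(F)$, the comparison specializes to the Hodge--Tate decompositions
\[H^1(B,C)=\mc D_s\otimes C,\qquad H^g_c(B-\Theta,C)=\mc E_s\otimes C.\]

The following estimate compares the norms on the two sides. It is a quantitative form of the known relation between the Higgs field and the Galois action, for which see \cite{LZ} and \cite{Pan}.

\begin{prop}\label{norms}
Let $s$ range over a bounded subset of $\mc S(F)$. There are tangent vectors $y_s\in T_s\mc S\otimes C$ such that
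\[\|x\|\asymp|\exp(\theta(y_s))x|\]
for all $x\in\mc D_s\otimes C$ and all $x\in\mc E_s\otimes C$, with constants independent of $s$ and $x$.
\end{prop}

\begin{proof}
Fix a model of $\mc S$ over a finite extension of $\Q_p$. The bounded set is covered by finitely many affinoids $W$ which have toric coordinates $T_1,\dots,T_r$ as in \cite[Lemma 5.2]{Scholze}, and on which the $\mc D^i$ and $\mc E^i$ are free. It suffices to treat one such $W$. Extract all $p$-power roots of the $T_i$ on $W_C$, and pass to a further pro-finite \'etale cover which trivializes both sheaves. We obtain an affinoid perfectoid space, whose ring we call $R$. By \cite[Corollary 6.15]{Scholze}, the sections of $\on{gr}^0\OB$ over it form a polynomial ring
\[R[Y]=R[Y_1,\dots,Y_r],\qquad Y_i=(T_i-[T_i^\flat])/t,\]
where $t\in B_{\dR}^+$ is the period of our system of roots of unity.

Let $M$ be the finite free $\Z_p$-module of sections of the second sheaf over this cover, and let $\theta_i=\theta(\partial/\partial T_i)$. The graded comparison is an isomorphism $\Phi\colon M\otimes R[Y]\to\mc E(W)\otimes R[Y]$. Its compatibility with connections says that $(\partial/\partial Y_i+\theta_i)\Phi(m)=0$ for all $m\in M\otimes R$. The $\theta_i$ commute and are nilpotent, so
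\[\Phi(m)=\exp\Big(-\sum_iY_i\theta_i\Big)\Phi_0(m),\]
where $\Phi_0\colon M\otimes R\to\mc E(W)\otimes R$ is the isomorphism obtained by setting $Y=0$.

Let $s\in W(F)$, and lift it to a $C$-point $\tilde s$ of the cover. Pullback to $\tilde s$ is a homomorphism $R[Y]\to\on{gr}^0B_{\dR}=C$. Let $y_i\in C$ be the image of $Y_i$, and set $y_s\coloneqq\sum_iy_i\,\partial/\partial T_i$. The Hodge--Tate decomposition at $s$ is then $\exp(-\theta(y_s))\Phi_0(\tilde s)$. The matrices of $\Phi_0$ and $\Phi_0^{-1}$ have finitely many entries, all in the Banach algebra $R$. Their values at $\tilde s$ are therefore bounded independently of $\tilde s$. This proves the estimate for $\mc E$. The same argument applies to $\mc D$, with the same $y_s$.
\end{proof}

The vectors $y_s$ are not bounded in general, because the fields of definition of the points $s$ may be arbitrarily ramified. We now construct points at which they are large.

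\section{Hecke sequences}

Let $A$ be a ppav of dimension $g\geq3$. We fix the following data:
\begin{itemize}
\item[--] vectors $e,e'\in\Lambda_0\coloneqq H^1(A,\Z_p)$ with $\ang{e,e'}=1$;
\item[--] a line $L\subset V_0=H^1(A,\mc O)\otimes C$;
\item[--] a finite subset $I\subset\on{Aut}(F)$ containing the identity.
\end{itemize}
Let $\Lambda'$ be the orthogonal complement of $e$ and $e'$ in $\Lambda_0$. For $n\geq0$, we consider the self-dual lattice
\[\Lambda_n\coloneqq\Z_p\,p^{-n}e\oplus\Lambda'\oplus\Z_p\,p^ne'.\]
An isogeny $A\to B$ identifies $L$ with a line in $H^1(B,\mc O)\otimes C$, which we still call $L$.

\begin{defin}\label{hecke}
A \emph{Hecke sequence} for these data is a family of isogenies $\phi_n\colon A\to B_n$ to ppav, indexed by an infinite set of integers $n\geq0$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The pullback of the polarization of $B_n$ is a multiple of the polarization of $A$, and $\phi_n^*H^1(B_n,\Z_p)=p^n\Lambda_n$.
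\item The pairs $(B_n,L)$ are good, and they form a bounded subset of $\mc P^\circ(C)$.
\item For each $\sigma\in I$, the points of $\mc S(F)$ lying over the $B_n^\sigma$ form a bounded set.
\end{enumerate}
\end{defin}

If $B$ is a ppav, $N$ is a prime and $\Gamma\subset B[N]$ is a Lagrangian subgroup, then $B/\Gamma$ is again a ppav. We need two facts about these quotients.

\begin{lemma}\label{cusp}
There is a bounded subset $\mc B$ of the coarse moduli space of ppav with the following property. For every ppav $B$ over $F$, the proportion of Lagrangians $\Gamma\subset B[N]$ such that $B/\Gamma\in\mc B$ tends to $1$ as the prime $N$ tends to infinity.
\end{lemma}

\begin{proof}
Fix a smooth projective toroidal compactification, over $\mc O_F$, of the moduli space of ppav with some level $m\geq3$ prime to $p$. Let $\delta(B)$ be the valuation of a local equation of the boundary at an $\mc O_F$-point defined by $B$. The set $\mc B\coloneqq\{\delta\leq1\}$ is bounded.

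Let $b_B$ be the monodromy pairing on the character group of the toric part of the semi-abelian reduction of $B$, computed with the valuation of $F$. By the description of the boundary charts \cite[Theorems IV.5.7 and IV.6.7]{FC}, $\delta(B)$ is a function of the isometry class of $b_B$ which is linear on each cone of the chosen decomposition. In particular, it is homogeneous of degree $1$ in $b_B$.

The $N$-torsion of the toric part is an isotropic subgroup of $B[N]$. The proportion of Lagrangians $\Gamma$ which meet it trivially is $1-O(1/N)$. For such $\Gamma$, the isogeny $B\to B/\Gamma$ is an isomorphism on toric parts, and it pulls the polarization back to $N$ times the polarization. By functoriality of the monodromy pairing, $b_{B/\Gamma}\cong b_B/N$. Thus $\delta(B/\Gamma)=\delta(B)/N\leq1$ for large $N$.
\end{proof}

\begin{lemma}\label{equi}
Let $(B,L)$ be a point of $\mc P$ with values in an algebraically closed field of characteristic zero. The proportion of Lagrangians $\Gamma\subset B[N]$ such that $(B/\Gamma,L)$ is good tends to $1$ as the prime $N$ tends to infinity.
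\end{lemma}

\begin{proof}
Since $\mc P^\circ$ is defined over $\Q$, we may assume that the field is $\C$. The space $\mc P(\C)$ is the quotient of $\on{Sp}_{2g}(\Z)\backslash\on{Sp}_{2g}(\R)$ by $\on U(1)\times\on U(g-1)$. The pairs $(B/\Gamma,L)$ are the images of the Hecke translates of a lift of $(B,L)$. As $N\to\infty$, the Hecke translates of any point become equidistributed for the invariant probability measure; see \cite{COU} and \cite{EO}. By Proposition \ref{good-exists}, the preimage of $\mc P-\mc P^\circ$ is a closed set of measure zero. The lemma follows.
\end{proof}

\begin{prop}\label{hecke-exists}
For every choice of $e,e',L$ and $I$, there exists a Hecke sequence.
\end{prop}

\begin{proof}
The sublattice $p^n\Lambda_n\subset\Lambda_0$ corresponds to an isogeny $A\to A_n$ of $p$-power degree. Since $\Lambda_n$ is self-dual, $p^{2n}$ times the polarization of $A$ descends to a principal polarization of $A_n$. So $A_n$ satisfies (i). This property is preserved when we divide $A_n$ by a Lagrangian subgroup of $A_n[N]$, for any prime $N\neq p$.

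For each $n$, apply Lemma \ref{cusp} to the finitely many $A_n^\sigma$ with $\sigma\in I$. After dividing $A_n$ by a suitable Lagrangian subgroup, we may assume that $A_n^\sigma\in\mc B$ for all $n$ and all $\sigma\in I$. Let $z_{n,\sigma}\in\mc P(C)$ be a point over $A_n^\sigma$, with $z_{n,\on{id}}=(A_n,L)$. These points form a bounded set, since $\mc P$ is proper over the moduli space of ppav. Passing to a subsequence, we may assume that $z_{n,\sigma}$ converges to a point $z_\sigma\in\mc P_C^{\an}$ for each $\sigma\in I$.

By Lemma \ref{equi}, there is a prime $N\neq p$ such that, at a geometric point over each $z_\sigma$, the proportion of Lagrangians whose quotient is not good is less than $1/|I|$. Let $\mc P_N\to\mc P$ be the finite cover given by level $N$ structures which are symplectic up to a scalar. Each Lagrangian $\Gamma\subset(\Z/N)^{2g}$ defines a quotient morphism $\pi_\Gamma\colon\mc P_N\to\mc P$. Choose a level structure on each $A_n$. It induces one on each conjugate, and so it lifts $z_{n,\sigma}$ to a point $\tilde z_{n,\sigma}$ of $\mc P_N$. Passing to a subsequence again, we may assume that $\tilde z_{n,\sigma}$ converges to a point $\tilde z_\sigma$ over $z_\sigma$.

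By the choice of $N$, there is a single $\Gamma$ such that $\pi_\Gamma(\tilde z_\sigma)$ lies in the open subspace $(\mc P^\circ_C)^{\an}$ for all $\sigma\in I$. After finitely many $n$ are discarded, the points $\pi_\Gamma(\tilde z_{n,\sigma})$ form a bounded subset of $\mc P^\circ(C)$. Therefore $B_n\coloneqq A_n/\Gamma$ satisfies (ii) and (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{thm}\label{criterion}
Let $A$ be an abelian variety of dimension $g\geq3$ over $F$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item the primal cohomology of every smooth theta divisor of a $g$-dimensional ppav vanishes on a dense open subset, and
\item there exist $\sigma,\sigma'\in\on{Aut}(F)$ such that $\dim(V_0^\sigma\cap V_0^{\sigma'})\leq1$.
\end{enumerate}
Then $\Sigma(A)$ is infinite-dimensional. In particular, this is the case if $g\in\{3,4,5\}$.
\end{thm}

\begin{proof}
The last assertion follows from the first, by Theorem \ref{ghc} and Lemma \ref{position}. After an isogeny and a conjugation, we may assume that $A$ is a ppav and that $\sigma'=\on{id}$. Suppose that $\Sigma(A)$ is finite-dimensional. Let $f$ and $\epsilon$ be given by Lemma \ref{functional}, and write
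\[f=\sum_{\sigma\in I}c_\sigma h_\sigma,\qquad c_\sigma\in C,\]
where $I$ is a finite set containing the identity.

\smallskip
\emph{Step 1: choice of a Hecke sequence.}
Fix a generator of $\bigwedge^{2g}\Lambda_0$. By Poincar\'e duality, the restriction of any $h\in\Sigma(A)$ to $H^g(A,C)$ is given by an element $\cl h\in\bigwedge^gV$. This element is primitive, because multiples of the polarization class vanish in $\U^g(A)$. The element $\cl f$ is non-zero and has weight $g-\epsilon$.

Let $\mathfrak u\subset\mathfrak{sp}(V)$ be the subspace of operators of degree $-1$, and let $\omega$ be a generator of $\bigwedge^gV_1$. The primitive vectors of weight $g-1$ form the subspace $\mathfrak u\,\omega$. After rescaling $\omega$, we therefore have
\[\cl f=\omega\ \text{ if }\epsilon=0,\qquad\cl f=u\,\omega\ \text{ for some }0\neq u\in\mathfrak u\ \text{ if }\epsilon=1.\]
If $\epsilon=0$, we let $u$ be any non-zero element of $\mathfrak u$. The quadratic forms $\ang{x,\Pi_0x}$ and $\ang{x,ux}$ on $V$ are non-zero, and $\Lambda_0$ is Zariski dense in $V$. Hence there is a vector $e\in\Lambda_0-p\Lambda_0$ such that
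\begin{equation}\label{choice}
\ang{e,\Pi_0e}\neq0,\qquad\ang{e,ue}\neq0.
\end{equation}
Choose $e'\in\Lambda_0$ with $\ang{e,e'}=1$, and set $v\coloneqq\Pi_0e$ and $L\coloneqq Cv$. By Proposition \ref{hecke-exists}, there is a Hecke sequence $\phi_n\colon A\to B_n$ for $e,e',L,I$. Let $s_n=(B_n,\Theta_n)$ be a point of $\mc S(F)$ over $B_n$. All implied constants below are independent of $n$.

We identify $H^q(B_n,C)$ with $\bigwedge^qV$ by means of $p^{-nq}\phi_n^*$. The integral cohomology becomes $\bigwedge^q\Lambda_n$, and we write $\|\cdot\|_n$ for the associated norm. In every degree $q$,
\begin{equation}\label{lattices}
p^{-n}\|x\|_0\leq\|x\|_n\leq p^n\|x\|_0.
\end{equation}
Since $\bigwedge^{2g}\Lambda_n=\bigwedge^{2g}\Lambda_0$, we may use our fixed generator to normalize Poincar\'e duality on $B_n$. By (a) and (\ref{to-u}), we have a map
\[p^{-ng}\phi_n^*\colon H^g(B_n-\Theta_n,C)\to\U^g(A)\otimes C.\]
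Its composition with any $h\in\Sigma(A)$ is an element $h^{(n)}\in H^g_c(B_n-\Theta_n,C)$, whose image in $\bigwedge^gV$ is $\cl h$. We will estimate $\|f^{(n)}\|$ in two ways.

\smallskip
\emph{Step 2: the upper bound.}
Let $\sigma\in I$. For the Hodge--Tate decomposition of $B_n^\sigma-\Theta_n^\sigma$, the form $h_\sigma$ kills all weights other than $g$. So $h_\sigma^{(n)}$ has weight $0$, that is, it lies in the fiber of $\mc E^0$ at $s_n^\sigma$. By Definition \ref{hecke}(iii), Proposition \ref{norms} applies to the points $s_n^\sigma$. The operators $\theta(\xi)$ vanish on $\mc E^0$ and $\mc D^0$, and $\mc E^0\cong\bigwedge^g\mc D^0$ by (\ref{levels}) and (\ref{ext}). Conjugation preserves the integral lattices, so we obtain
\[\|h_\sigma^{(n)}\|\asymp|h_\sigma^{(n)}|\asymp|\cl h_\sigma|\asymp\|\cl h_\sigma\|_n\leq p^n\|\cl h_\sigma\|_0,\]
where the norms $|\cdot|$ are taken at $s_n^\sigma$. Summing over $I$ gives
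\begin{equation}\label{upper}
\|f^{(n)}\|\ll p^n.
\end{equation}

\smallskip
\emph{Step 3: the tangent vectors.}
From now on the norms $|\cdot|$ are taken at $s_n$. By Definition \ref{hecke}(i), the action of $\theta$ on $\mc D_{s_n}\otimes C=V$ identifies $T_{s_n}\mc S\otimes C$ with $\mathfrak u$. Let $y_n\in\mathfrak u$ be the vector attached to $s_n$ by Proposition \ref{norms}. For $x_0\in V_0$ and $x_1\in V_1$, we have
\begin{equation}\label{h1}
\|x_0+x_1\|_n\asymp\max(|x_0+y_nx_1|,\,|x_1|).
\end{equation}
Let $(a,P)$ be either of the pairs $(y_n,-\Pi_0)$ and $(u,u)$. In both cases $P\colon V\to V_0$ does not depend on $n$. We claim that, for large $n$,
\begin{equation}\label{rank-one}
a=a'+a'',\qquad a'\in C\xi_L,\qquad|a'|\gg p^{2n},\qquad|a''|\ll p^n.
\end{equation}

By the definition of $\Lambda_n$, every $x\in V$ satisfies $\|x\|_n\geq p^n|\ang{e,x}|$, and $\|x\|_n\leq\|x\|_0$ if $\ang{e,x}=0$. For $w\in V_0$, the vector $w-\ang{e,w}\ang{e,v}^{-1}v$ is orthogonal to $e$. Since $|\cdot|\asymp\|\cdot\|_n$ on $V_0$, the class of $w$ in $V_0/L$ therefore has norm $\ll\|w\|_0$.

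Given $x_1\in V_1$, set $x\coloneqq x_1-y_nx_1$. Then $ax_1=Px$, and $\|x\|_n\asymp|x_1|$ by (\ref{h1}). So the class of $ax_1$ in $V_0/L$ has norm
\[\ll\|Px\|_0\ll\|x\|_0\leq p^n\|x\|_n\ll p^n|x_1|.\]
Now view $a$ as a symmetric tensor in $V_0\otimes V_0$. We have shown that its image in $(V_0/L)\otimes V_0$ has norm $\ll p^n$, and by symmetry so does its image in $V_0\otimes(V_0/L)$. Hence $a=a'+a''$ with $a'\in L\otimes L=C\xi_L$ and $|a''|\ll p^n$.

Next take $x=p^{-n}e$, with components $x_0$ and $x_1$. We have $\|x\|_n=1$, so (\ref{h1}) gives $|x_1|\ll1$ and $|ax_1-Px|\ll1$. On the other hand,
\[|Px|\asymp\|Px\|_n\geq p^n|\ang{e,Px}|=p^{2n}|\ang{e,Pe}|,\]
and $\ang{e,Pe}\neq0$ by (\ref{choice}). Thus $|a|\gg p^{2n}$ for large $n$, which proves (\ref{rank-one}).

\smallskip
\emph{Step 4: the lower bound.}
Let $\omega_n\in\mc E^g_{s_n}\otimes C$ be the element which maps to $\omega$. The component of weight $g$ of $\exp(-y_n)\omega$ is $\omega$. Taking the $g$-th exterior power of (\ref{h1}) and using (\ref{lattices}), we get
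\begin{equation}\label{omega}
|\omega_n|\asymp\|\exp(-y_n)\omega\|_n\geq p^{-n}\|\exp(-y_n)\omega\|_0\gg p^{-n}.
\end{equation}

Since $f=f\circ\Pi_\epsilon$, the element $f^{(n)}$ lies in $\mc E^{g-\epsilon}_{s_n}\otimes C$. By (\ref{inj}), it is determined by its image $\cl f$. So $f^{(n)}=\omega_n$ if $\epsilon=0$, and $f^{(n)}=\theta(u)\omega_n$ if $\epsilon=1$. Set $a=y_n$ in the first case and $a=u$ in the second. The component of $\exp(\theta(y_n))f^{(n)}$ in $\mc E^{g-2}$ is $\theta(y_n)\theta(a)\omega_n$, up to a factor $1/2$ when $\epsilon=0$. Proposition \ref{norms} gives
\[\|f^{(n)}\|\gg|\theta(y_n)\theta(a)\omega_n|.\]
Decompose $y_n=y_n'+y_n''$ and $a=a'+a''$ as in (\ref{rank-one}). The pairs $(B_n,L)$ are bounded in $\mc P^\circ$, and so
\[|\theta(y_n')\theta(a')\omega_n|\gg|y_n'|\,|a'|\,|\omega_n|.\]
By (\ref{rank-one}), each of the three other terms in the expansion of $\theta(y_n)\theta(a)\omega_n$ has norm $\ll p^{-n}|y_n'|\,|a'|\,|\omega_n|$. Together with (\ref{omega}), this shows that for large $n$
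\[\|f^{(n)}\|\gg|y_n'|\,|a'|\,|\omega_n|\gg p^{2n}\cdot p^{2n}\cdot p^{-n}=p^{3n}.\]
This contradicts (\ref{upper}).
\end{proof}

To return to coefficients in $\Z/p$, we set
\[\widehat{CH}{}^i(X,j)\coloneqq\Big(\varprojlim_rCH^i(X,j;\Z/p^r)\Big)\otimes\Q\]
for a smooth projective variety $X$. Chow correspondences with rational coefficients act on these $\Q_p$-vector spaces.

\begin{lemma}\label{nakayama}
If $\widehat{CH}{}^i(X,j)$ is infinite-dimensional, then $CH^i(X,j;\Z/p)$ is infinite.
\end{lemma}

\begin{proof}
Write $M_r=CH^i(X,j;\Z/p^r)$, and suppose that $M_1$ is finite. The exact sequences $M_{r-1}\xrightarrow{p}M_r\to M_1$ show that every $M_r$ is finite. Passing to the limit, they show that the abelian pro-$p$ group $M=\varprojlim M_r$ satisfies $M/p\subset M_1$. Thus $M$ is a finitely generated $\Z_p$-module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unram}]
By Suslin rigidity, unramified cohomology and higher Chow groups with finite coefficients do not change under extensions of algebraically closed fields; see \cite[\S4]{SV} and \cite{Jannsen}. The varieties $A$ and $Y$ are defined over a countable algebraically closed field, which embeds in $F$. We may therefore assume that the base field is $F$.

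Set $q=g+m$. Passing to the limit in (\ref{bl}), we see that the kernel of
\[\widehat H^q_{\nr}(A\times Y)\to\widehat{CH}{}^{q-1}(A\times Y,q-3)\]
is a quotient of $H^q(A\times Y,\Q_p)$, and so is finite-dimensional. By Theorem \ref{criterion} and Proposition \ref{product}, the map
\begin{equation}\label{final}
\U^g(A)\otimes H^m(Y,\Q_p)\to\widehat{CH}{}^{q-1}(A\times Y,q-3)
\end{equation}
has infinite-dimensional image. By Lemma \ref{nakayama}, $CH^{q-1}(A\times Y,q-3;\Z/p)$ is infinite. By (\ref{bl}), so is $H^q_{\nr}(A\times Y,\Z/p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Again we may work over $F$. The abelian variety $A$ is isogenous to $A'\times Y$, where $A'$ and $Y$ are abelian varieties of dimensions $g$ and $d-g$. Isogenous abelian varieties have isomorphic Chow motives with rational coefficients. By Lemma \ref{nakayama}, it suffices to show that $\widehat{CH}{}^i(A'\times Y,j)$ is infinite-dimensional.

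Set $m=j+3-g$ and $b=i-j-2$. Our assumptions say that $m\geq0$, $b\geq0$ and $m+b\leq\dim Y$. In particular $H^0(Y,\Omega^m)\neq0$. Let $W\subset\widehat{CH}{}^{j+2}(A'\times Y,j)$ be the image of (\ref{final}) for $A'$ and $Y$; it is infinite-dimensional. Multiplication by $2$ on $Y$ acts on $W$ as $2^m$. Hence $W$ lies in the summand cut out by the $m$-th Deninger--Murre projector of $Y$ \cite{DM}. Let $\eta$ be a symmetric ample divisor class on $Y$. By K\"unnemann's hard Lefschetz theorem for the Chow motive of $Y$ \cite{Ku}, multiplication by $\eta^{\dim Y-m}$ is injective on this summand. Therefore multiplication by $\eta^b$ embeds $W$ in $\widehat{CH}{}^i(A'\times Y,j)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-top}]
If $d\leq2$, the third term of (\ref{bl}) vanishes for $q=d$, so $H^d_{\nr}(A,\Z/p)$ is finite. Suppose that $d\geq3$. Either $A$ has a simple factor of dimension $3$, $4$ or $5$, or some product of its simple factors has dimension $3$ or $4$. Theorem \ref{main}, with $(i,j)=(d-1,d-3)$, and (\ref{bl}) show that $H^d_{\nr}(A,\Z/p)$ is infinite.

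Let $k$ be a function field of transcendence degree $r$ over the base field, and let $I(k)$ be the fundamental ideal of its Witt ring. Then $I(k)^{r+1}=0$, and the Milnor conjecture \cite{OVV} gives an isomorphism $I(k)^r\cong H^r(k,\Z/2)$ which is compatible with residues. Applying this to the function fields of $A$ and of its divisors, we see that $H^d_{\nr}(A,\Z/2)$ embeds in the unramified Witt group of $A$.
\end{proof}

\begin{rmk}\label{higher}
The bound $g\leq5$ was used only to verify (a) and (b) in Theorem \ref{criterion}. The proof of Lemma \ref{position} shows that (b) holds in every dimension if $G=\on{GSp}_{2g}$. It also holds if $A$ has complex multiplication, since then $J_\kappa=-J_{\on{id}}$. For these abelian varieties, the general Hodge conjecture for theta divisors would therefore imply Theorem \ref{unram} for all $g\geq3$. We do not know whether (a) holds when $g\geq6$.
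\end{rmk}

\end{document}
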